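\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bP}{{\mathbf P}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\Xt}{\widetilde X}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remintro}[thmintro]{Remark}
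\numberwithin{equation}{section}

\begin{document}

\title{{\bf Brauer classes of large order on \\ rationally connected threefolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use rational curves in moduli spaces of K3 surfaces to construct, for every integer $n\leq 42$, a smooth projective rationally connected complex threefold carrying a Brauer class of order $n$. In particular, every prime $\ell\leq 41$ occurs in the Artin-Mumford invariant of such a threefold. The examples are resolutions of nodal Fano hypersurfaces of degree $42$ in $\PP(1,1,6,14,21)$, and we show that no larger prime occurs for these hypersurfaces. We deduce that the torsion order of a very general member of this family is $\lcm(1,\dots,42)$, up to a possible factor of $2$.
\end{abstract}

\section{Introduction}
Let $Y$ be a smooth projective complex variety and $n$ a positive integer. The unramified cohomology group $H^i_{ur}(Y/\C,\mu_n^{\otimes j})$ of Colliot-Th\'el\`ene and Ojanguren \cite{CTO} is made up of the Galois cohomology classes of $\C(Y)$ with no residue along any divisor of $Y$. It depends only on the stable birational class of $Y$. The group $H^2_{ur}(Y/\C,\mu_n)$ is the $n$-torsion of the Brauer group $\Br(Y)$. When $Y$ is rationally connected, $\Br(Y)$ is the torsion subgroup of $H^3(Y,\Z)$, the invariant with which Artin and Mumford \cite{AM} proved that a certain unirational threefold is not rational. Their class has order $2$.

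If the dimension is allowed to grow, all primes and all degrees $i\geq 2$ occur on rationally connected varieties. This was proved by Asok \cite{Asok}, after work of Saltman, Colliot-Th\'el\`ene-Ojanguren and Peyre \cite{Saltman,CTO,Peyre}. Asok then asked what can happen in a fixed dimension \cite[Question 4.5]{Asok}. Schreieder \cite{Schreieder} produced classes of degree $i$ and order $n$ in dimension $d$ whenever $\log_2(n+1)\leq i\leq d+1-n$; for threefolds this gives only $n=2$. The smooth Fano varieties of Ottem and Rennemo \cite{OR} also have $2$-torsion, and have dimension at least $4$.

For a rationally connected threefold, the Brauer group accounts for all unramified cohomology of positive degree \cite{CTV}. The problem thus becomes \cite[Question 4.9]{Asok}: which primes can divide the order of this group? As Asok explains \cite[Remark 4.10]{Asok}, conic bundles can contribute only the prime $2$, and del Pezzo fibrations only the primes $2$, $3$ and $5$. By the minimal model program, any other prime has to come from a singular Fano threefold. We know of no published example involving an odd prime. Our main result shows that singular Fano threefolds go far beyond these three primes.

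\begin{thmintro}[See Theorem \ref{thm:main} and Corollary \ref{cor:vanishing}]
\label{thmintro:main}
For every positive integer $n\leq 42$, there is a smooth projective rationally connected complex threefold whose Brauer group contains an element of order $n$. One can take a resolution of a nodal Fano hypersurface of degree $42$ in $\PP(1,1,6,14,21)$. A prime $\ell$ divides the order of the Brauer group of some such resolution if and only if $\ell\leq 41$.
\end{thmintro}

The word ``nodal'' allows the three quotient singularities that a general member of the family has (Definition \ref{defn:nodal}). When $n$ has a prime factor $\ell\geq 7$, the examples are not stably birational to any three-dimensional conic bundle or del Pezzo fibration (Corollary \ref{cor:fibrations}).

The hypersurfaces in question carry a pencil of K3 surfaces, and so correspond to rational curves of degree one in a moduli space of K3 surfaces. A sufficiently general rational curve of this degree in the moduli space of K3 surfaces \emph{with a Brauer class of order $n$} gives a threefold with a Brauer class of order $n$. The difficulty is to find such curves. We begin with a Shimura curve, the double of the regular right-angled hyperbolic hexagon. Its monodromy is so small that it lifts to these covers for every $n$. Each time the lift meets the fixed locus of a reflection preserving the Brauer class, its normal bundle becomes more positive, and nine independent reflections make the curve free. What remains is a calculation in a lattice of rank $9$, which can be checked by hand.

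\begin{remintro}
The description of the moduli space is due to Brieskorn and Looijenga \cite{Brieskorn,Looijenga}. The principle that a large supply of reflections forces an orthogonal modular variety to contain many rational curves is due to Gritsenko and Hulek \cite{GH}. Our use of poles of the normal bundle is modelled on \cite{GHS}. The lattice calculation was guided by the F-theory picture in which a field of large charge breaks a gauge group to a large cyclic group; compare Raghuram and Taylor \cite{RT}.
\end{remintro}

The torsion order $\Tor(Y)$ of a rationally connected variety is the least positive multiple of the diagonal that admits a decomposition in the Chow group \cite{CL}. It divides the degree of every dominant rational map $\PP^{\dim Y}\dashrightarrow Y$. Okada \cite{Okada} showed, by reduction to positive characteristic, that a very general hypersurface in our family is not stably rational. Feeding all the examples of Theorem \ref{thmintro:main} into the specialization method of Voisin and Colliot-Th\'el\`ene-Pirutka \cite{Voisin,CTP} determines its torsion order almost exactly. Set
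\[
L=\lcm(1,2,\dots,42)=219\,060\,189\,739\,591\,200.
\]

\begin{thmintro}[See Theorem \ref{thm:torsion}]
The torsion order of a resolution of a very general hypersurface of degree $42$ in $\PP(1,1,6,14,21)$ is $L$ or $2L$. In particular, if this rationally connected threefold is unirational, then every unirational parametrization has degree divisible by $L$.
\end{thmintro}

We do not decide whether primes larger than $41$ occur on other rationally connected threefolds, so that part of Asok's question is not answered here. We return to it at the end of the paper.

\section{Unramified cohomology and K3 fibrations}
Varieties are defined over $\C$ unless we say otherwise. We identify $\mu_n$ with $\Z/n$, and \'etale with singular cohomology for finite coefficients. A \emph{root} of an even lattice is a vector $\delta$ with $\delta^2=-2$, and $s_\delta(z)=z+(z\cdot\delta)\delta$ is the corresponding reflection.

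\subsubsection*{Hypersurfaces of degree $42$}
Let $t=(t_j)$ be coordinates on $\C^{11}$, indexed by $j\in\{4,10,12,16,18,22,24,28,30,36,42\}$, and let $\C^*$ act by $\lambda\cdot t=(\lambda^jt_j)$. Write $M_t\subset\A^3$ for the zero locus of
\begin{align*}
F_t={}&y^2+x^3+w^7+(t_4w^4+t_{10}w^3+t_{16}w^2+t_{22}w+t_{28})x\\
&+t_{12}w^5+t_{18}w^4+t_{24}w^3+t_{30}w^2+t_{36}w+t_{42}.
\end{align*}

\begin{defn}
A \emph{line} in a complex manifold $Z$ with $\C^*$-action is an equivariant holomorphic map $\sigma:\C^2\setminus 0\to Z$. The equivariant bundle $\sigma^*TZ$ descends to a vector bundle $N_\sigma$ on $\PP^1$. The line is \emph{free} if $N_\sigma$ is globally generated.
\end{defn}

A line $\tau$ in $\C^{11}$ is a collection of binary forms $t_j(s_0,s_1)$ of degree $j$. The equation $F_{\tau(s_0,s_1)}(w,x,y)=0$ then defines a Cartier divisor $X=X_\tau$ of degree $42$ in $\bP=\PP(1,1,6,14,21)$, with coordinates $s_0,s_1,w,x,y$. Completing powers in $y$, $x$ and $w$ puts a general hypersurface of degree $42$ in this form.

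The hypersurface $X$ is quasi-smooth along the curve $s_0=s_1=0$. On this curve it meets the singular locus of $\bP$ transversally in three points, which are quotient singularities of types $\frac12(1,1,1)$, $\frac13(1,1,2)$ and $\frac17(1,1,6)$. The complement $X^\circ$ of the curve maps to $\PP^1$ by $(s_0:s_1)$, with fibers $M_{\tau(s_0,s_1)}$.

\begin{defn}
\label{defn:nodal}
A \emph{nodal hypersurface} is a hypersurface $X=X_\tau$ such that $X^\circ$ has at worst ordinary double points (possibly none).
\end{defn}

A nodal hypersurface has terminal singularities and $-K_X=\O(1)$, so it is rationally connected \cite{Zhang}. Fix a projective toric resolution $\bP'\to\bP$ that is an isomorphism over the smooth locus, and let $X'\subset\bP'$ be the pullback of $X$. By transversality, $X'$ is smooth over the three quotient singularities. Blowing up the nodes of $X'$ gives a smooth projective model $\Xt$ of $X$.

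\subsubsection*{The results of Brieskorn and Looijenga}
Let $T$ be the even unimodular lattice of signature $(2,10)$. Let $\Omega$ be one of the two components of
\[
\{\omega\in T\otimes\C \mid \omega^2=0,\ \omega\cdot\bar\omega>0\},
\]
and let $\Gamma\subset O(T)$ be its stabilizer. The group $\Gamma$ contains the reflections in roots and acts properly discontinuously. We let $\lambda\in\C^*$ act on $\Omega$ as multiplication by $\lambda^{-1}$. The tangent space of $\Omega$ at $\omega$ is $\omega^\perp\subset T\otimes\C$. Write $R_\omega$ for the finite root system formed by the roots of $T$ orthogonal to $\omega$.

Let $S\subset\C^{11}$ be the open set where $M_t$ has at worst rational double points. For $t\in S$, the minimal resolution of $M_t$ is an open subset of a K3 surface $\Sigma_t$, which is elliptically fibered by $w$. Its complement consists of the zero section and a fiber of type $II^*$ over $w=\infty$. These ten curves span a unimodular sublattice of $H^2(\Sigma_t,\Z)$, whose orthogonal complement is isomorphic to $T$.

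\begin{thm}[\cite{Brieskorn,Looijenga}; see also {\cite[\S\S 3--4]{HU}}]
\label{thm:period}
The periods of the $2$-form $dw\wedge dx/y$ on $\Sigma_t$ define a $\C^*$-equivariant isomorphism $S\cong\Omega/\Gamma$. If $t$ has period $\omega$, then $R_\omega$ is the root system generated by the exceptional curves over the singular points of $M_t$.
\end{thm}

For a homomorphism $\alpha:T\to\Z/n$, let $\Gamma_\alpha\subset\Gamma$ be its stabilizer, and let
\[
\pi:\Omega\longrightarrow S_\alpha:=\Omega/\Gamma_\alpha
\]
be the quotient map.

\begin{lem}
\label{lem:stabilizers}
Let $\omega\in\Omega$.
\begin{itemize}
\item[i)] The sublattice $\Z R_\omega\subset T$ is primitive.
\item[ii)] The stabilizer of $\omega$ in $\Gamma$ is the Weyl group of $R_\omega$.
\item[iii)] The stabilizer of $\omega$ in $\Gamma_\alpha$ is generated by the $s_\delta$ with $\delta\in R_\omega$ and $\alpha(\delta)=0$.
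\end{itemize}
In particular, $S_\alpha$ is a complex manifold.
\end{lem}

\begin{proof}
Let $t\in S$ have period $\omega$. The ten curves at infinity and $R_\omega$ span the sublattice of $\Pic(\Sigma_t)$ generated by the zero section and the fiber components. The quotient of $\Pic(\Sigma_t)$ by this sublattice is the Mordell-Weil group, whose torsion injects into the smooth locus of any fiber (see \cite{SS}). For the fiber of type $II^*$, that smooth locus is the additive group. This proves (i).

Since $\Omega/\Gamma\cong S$ is smooth, the Chevalley-Shephard-Todd theorem shows that the stabilizer of $\omega$ is generated by elements fixing a hypersurface of $\Omega$. Such an element fixes a hyperplane of $T\otimes\C$. It is therefore the reflection in a primitive vector $\delta\in T$ orthogonal to $\omega$. Then $\delta^2<0$, and unimodularity of $T$ forces $\delta^2=-2$. This proves (ii).

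For (iii), choose $a\in\frac1nT$ such that $\alpha(z)=n(a\cdot z)$ modulo $n$. Suppose an element $\gamma$ of the Weyl group fixes $\alpha$. Then $\gamma a-a$ lies in $T\cap\Q R_\omega$, which is $\Z R_\omega$ by (i). Thus $\gamma$ is the linear part of an element of the affine Weyl group that fixes $a$. The stabilizer of a point in an affine Weyl group is generated by reflections \cite[V \S 3.3]{Bourbaki}. Hence $\gamma$ is a product of reflections $s_\delta$ with $a\cdot\delta\in\Z$, that is, with $\alpha(\delta)=0$. Conversely, these reflections fix $\alpha$. Smoothness of $S_\alpha$ follows from (iii), again by the Chevalley-Shephard-Todd theorem.
\end{proof}

\subsubsection*{Constructing Brauer classes from free lines}

\begin{prop}
\label{prop:brauer}
Suppose $\alpha:T\to\Z/n$ is surjective and $S_\alpha$ contains a free line. Then there is a nodal hypersurface $X$ such that $\Br(\Xt)$ contains an element of order $n$.
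\end{prop}

\begin{proof}
\emph{Step 1: moving the line.} Lines in $S_\alpha$ are the sections of the holomorphic fiber bundle $(S_\alpha\times(\C^2\setminus0))/\C^*\to\PP^1$, and $N_\sigma$ is the normal bundle of the section. For a free line we have $H^1(N_\sigma)=0$. By Kodaira's theorem \cite{Kodaira}, the nearby lines form a complex manifold $H$ with tangent space $H^0(N_\sigma)$. After shrinking $H$, evaluation at any point of $\C^2\setminus0$ is a submersion $H\to S_\alpha$.

Let $D\subset S_\alpha$ be the image of the locus where $R_\omega\neq\emptyset$, and $D'\subset D$ the image of the locus where $R_\omega$ has rank at least $2$. Both are $\C^*$-stable, $D'$ has codimension $2$, and $D\setminus D'$ is a smooth hypersurface by Lemma \ref{lem:stabilizers}. By Sard's theorem, almost every $\sigma\in H$ avoids $D'$ and is transverse to $D$. As $T$ is countable, we may also require that the period $\sigma(1,0)$ be orthogonal to no non-zero vector of $T$. Fix such a $\sigma$, let $\tau$ be its image in $S$, and set $X=X_\tau$.

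\emph{Step 2: $X$ is nodal.} Each singular fiber $M_t$ of $X^\circ\to\PP^1$ has a period $\omega$ with $R_\omega=\{\pm\delta\}$, and so has a single node. Choose local coordinates $(z,z')\in\C\times\C^{10}$ at $\omega$ in which $s_\delta$ changes the sign of $z$. Then $(z^2,z')$ are local coordinates on $S$. By the Morse lemma with parameters, the family over $S$ has an equation $\zeta_1^2+\zeta_2^2+\zeta_3^2=G(t)$ near the node. We have $dG\neq0$ because $\partial F_t/\partial t_{42}=1$. Since $G$ and $z^2$ have the same zeros, $G$ is a unit times $z^2$.

On $S_\alpha$, a reduced local equation for $D$ is $z^2$ if $\alpha(\delta)=0$, and $z$ otherwise. By transversality, $G\circ\tau$ vanishes to order $1$ in the first case and $2$ in the second. Accordingly, $X^\circ$ is smooth or has an ordinary double point at the node of the fiber.

\emph{Step 3: a class of order $n$.} Let $V\subset\{s_0\neq0\}\subset\PP^1$ be the open set over which the fibers are smooth, and let $X_V\subset X^\circ$ be its preimage. The surfaces $\Sigma_t$ give a relative normal crossings compactification of $X_V\to V$, so this map is a topological fiber bundle. For smooth $M_t$, a choice of period $\omega\in\Omega$ over $t$ identifies $H^2(M_t,\Z/n)$ with $\Hom(T,\Z/n)$, and this identification is $\Gamma$-equivariant. The lift $\sigma$ of $\tau$ therefore makes $\alpha$ into a global section of the local system on $V$ with fibers $H^2(M_t,\Z/n)$.

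Since $V$ has the homotopy type of a graph, this section comes from $H^2(X_V,\Z/n)$. Let $\beta\in\Br(X_V)$ be the image of such a lift; it is killed by $n$. For $t=\tau(1,0)$, the group $\Pic(\Sigma_t)$ is spanned by the ten curves at infinity, so $\Pic(M_t)=0$. By the Kummer sequence, $H^2(M_t,\Z/n)$ injects into $\Br(M_t)$. Thus $\beta|_{M_t}$ has order $n$, and so does $\beta$.

\emph{Step 4: $\beta$ is unramified.} The prime divisors of $X$ not meeting $X_V$ are closures of fibers $M_t$. The residue of $\beta$ along such a divisor lies in $H^1(M_t^{sm},\Z/n)$. Now $M_t^{sm}$ is the complement in $\Sigma_t$ of ten or eleven curves $C_i$, and $\Sigma_t$ is simply connected. Hence
\[
H^1(M_t^{sm},\Z/n)=\ker\Big(\bigoplus\nolimits_i\Z/n\cdot[C_i]\longrightarrow H^2(\Sigma_t,\Z/n)\Big),
\]
which is zero by Lemma \ref{lem:stabilizers}(i). By purity \cite[\S 6]{Grothendieck}, $\beta$ extends to the smooth locus of $X$.

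It remains to treat the exceptional divisors of $\Xt\to X$. Over a node, the residue lies in $H^1(\PP^1\times\PP^1,\Z/n)=0$. At a quotient singularity, the punctured henselization of $X$ is a free quotient $U/\mu_r$, where $U$ is the punctured spectrum of a regular strictly henselian local ring of dimension $3$. We have $\Pic(U)=\Br(U)=0$, so the Hochschild-Serre spectral sequence gives
\[
\Br(U/\mu_r)=H^2(\mu_r,\O(U)^*)=H^2(\mu_r,\C^*)=0.
\]
Thus $\beta$ has no residue along any divisor over this point, and $\beta\in\Br(\Xt)$.
\end{proof}

\section{A vanishing result}
In this section we bound the unramified cohomology of all nodal hypersurfaces. Let $Y$ be a smooth projective rationally connected variety with function field $K$. Let $p\in Y(K)$ be the generic point and $o\in Y(\C)$ any point. Then $\Tor(Y)$ is the order of $[p]-[o]$ in $\CH_0(Y_K)$, and it kills the unramified cohomology of $Y$ in positive degrees \cite{CL}. The proof below adapts Roitman's argument with osculating lines (see \cite[Proposition 4.1]{CL}) to weighted projective space. Comparing exponents of primes gives
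\[
N:=\frac{42!}{6!\,14!\,21!}=2^6\cdot3^3\cdot5^2\cdot7\cdot11\cdot13\cdot17\cdot19\cdot23\cdot29\cdot31\cdot37\cdot41=2L.
\]

\begin{thm}
\label{thm:vanishing}
If $X$ is a nodal hypersurface, then $\Tor(\Xt)$ divides $2L$.
\end{thm}

\begin{proof}
Let $K=\C(X)$, and write the generic point as $p=(1,a,w_0,x_0,y_0)$. Substitute the binary forms
\begin{equation}
\label{eqn:curve}
\begin{gathered}
s_0=u,\qquad s_1=au+cv,\\
w=\sum_{j=0}^6w_ju^{6-j}v^j,\qquad x=\sum_{j=0}^{14}x_ju^{14-j}v^j,\qquad y=\sum_{j=0}^{21}y_ju^{21-j}v^j
\end{gathered}
\end{equation}
in the equation of $X$. The result has the form $\sum_{j=1}^{42}\Phi_ju^{42-j}v^j$. Here the $\Phi_j$ are polynomials over $K$ in the $42$ unknowns $c$ and $w_j,x_j,y_j$ with $j\geq1$. If $c$ has weight $1$ and $w_j,x_j,y_j$ have weight $j$, then $\Phi_j$ is homogeneous of weight $j$.

We claim that the origin is the only common zero of the $\Phi_j$ over $\bar K$. Any other zero gives a non-constant rational curve on $X_{\bar K}$ through $p$. If $c=0$, the curve lies in a fiber of $X^\circ\to\PP^1$. The geometric generic fiber is then uniruled, which is impossible because it is birational to a K3 surface. If $c\neq0$, the curve is a section of $X^\circ\to\PP^1$ and has degree $1$ with respect to $-K_X$. Since $X$ is terminal, its strict transform on $\Xt$ has anticanonical degree at most $1$. But a rational curve through the generic point of $\Xt$ is free, and so has anticanonical degree at least $2$ \cite[II.3]{Kollar}. This proves the claim.

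It follows that $\Phi=(\Phi_j):\A^{42}_K\to\A^{42}_K$ is finite and flat. Its degree is the product of the weights of the $\Phi_j$ divided by the product of the weights of the unknowns, namely $N$. Let $Z=\Phi^{-1}(0,\dots,0,1)$, and let $m_z$ be the multiplicity of $z\in Z(\bar K)$, so that $\sum m_z=N$.

For $z\in Z(\bar K)$, the equation of $X$ takes the value $v^{42}$ on the forms \eqref{eqn:curve}. These forms therefore have no common zero, and they define a morphism $g_z:\PP^1\to\bP_{\bar K}$ sending $(1:0)$ to $p$. It lifts to $\bP'_{\bar K}$, and the cycle $C_z=g_{z*}[\PP^1]$ satisfies $X'\cdot C_z=42[p]$.

The group $\mu_{42}$ acts on $Z$ by rescaling $v$, and this action preserves $m_z$ and $C_z$. If the stabilizer of $z$ has order $e$, then the orbit of $z$ has $42/e$ elements. Moreover $g_z$ then factors through $\PP^1/\mu_e$, so the cycle $C_z$ is divisible by $e$. Consequently $\sum m_zC_z=42\,C$ for a cycle $C$ with integer coefficients. This cycle is Galois invariant, hence defined over $K$, and $X'\cdot C=N[p]$.

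Since $\bP'$ is toric, $\CH_1(\bP')\to\CH_1(\bP'_K)$ is surjective. Thus the class $N[p]\in\CH_0(X'_K)$ comes from $\CH_0(X')=\Z[o]$, and equals $N[o]$. Finally, the fibers of $\Xt\to X'$ are points or smooth complex quadric surfaces, so
\begin{equation}
\label{eqn:ch0}
\CH_0(\Xt_K)\longrightarrow\CH_0(X'_K)
\end{equation}
is an isomorphism by \cite[Proposition 1.8]{CTP}.
\end{proof}

\begin{cor}
\label{cor:vanishing}
If $X$ is a nodal hypersurface and $\ell\geq43$ is prime, then $H^i_{ur}(\Xt/\C,\Z/\ell)=0$ for all $i>0$. In particular, $\Br(\Xt)$ has no $\ell$-torsion.
\end{cor}

\section{Non-vanishing results}
By Proposition \ref{prop:brauer}, our task is to find free lines in the spaces $S_\alpha$. We first write $T$ in convenient coordinates, then exhibit a line, and then choose $\alpha$ so that this line is free.

\subsubsection*{A model for the lattice $T$}
Give $A=\Z^3$ the quadratic form
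\[
\xi^2=\tfrac16(-3\xi_1^2+\xi_2^2+\xi_3^2).
\]
Next, take a Euclidean space with orthogonal basis $e_1,e_2,e_3,e_4,k_1,k_2,k_3,f,g$, where
\[
|e_i|^2=1,\qquad |k_i|^2=\tfrac12,\qquad |f|^2=|g|^2=\tfrac16.
\]
Let $D_4^*$ be the lattice of vectors $d=\sum d_ie_i$ with all $d_i\in\Z$ or all $d_i\in\Z+\frac12$. The norm $|d|^2$ is an integer, and it is even exactly when $2d_1$ and $\sum d_i$ are both even. We abbreviate $\frac12(e_1-e_2-e_3+e_4)$ to $h_{+--+}$, and similarly for other signs.

Let $\Lambda$ be the lattice of vectors
\[
v=d+m_1k_1+m_2k_2+m_3k_3+af+bg,\qquad d\in D_4^*,\quad m_i,a,b\in\Z,
\]
such that, with $m=m_1+m_2+m_3$,
\begin{equation}
\label{eqn:lambda}
2d_1\equiv a+m,\qquad \textstyle\sum d_i\equiv b+m \pmod 2.
\end{equation}
Consider the pairs $(\xi;v)\in A\oplus\Lambda$ satisfying
\begin{equation}
\label{eqn:glue}
(\xi_2,\xi_3)\equiv(a,b)\pmod 3,\qquad \xi_i\equiv m_i+a+b\pmod 2\quad(i=1,2,3),
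\end{equation}
with the quadratic form $\xi^2-|v|^2$.

\begin{lem}
These pairs form an even unimodular lattice of signature $(2,10)$.
\end{lem}

\begin{proof}
For evenness we must show that the integer
\[
6(\xi^2-|v|^2)=-3\xi_1^2+\xi_2^2+\xi_3^2-6|d|^2-3\textstyle\sum m_i^2-a^2-b^2
\]
is divisible by $12$. It is divisible by $3$ by \eqref{eqn:glue}. Let $\nu$ be the number of odd $m_i$. If $a+b$ is odd, then $3-\nu$ of the $\xi_i$ are odd and $|d|^2$ is odd, so modulo $4$ the integer is $(3-\nu)+2+\nu-1\equiv0$. If $a+b$ is even, then $\nu$ of the $\xi_i$ are odd and $|d|^2\equiv a+\nu$ modulo $2$, so modulo $4$ the integer is $\nu+2(a+\nu)+\nu-2a\equiv0$.

The determinant of $A$ has absolute value $1/72$. The conditions \eqref{eqn:lambda} define a subgroup of index $4$, so $\Lambda$ has determinant $4^2\cdot\frac14\cdot\frac18\cdot\frac1{36}=1/72$. The conditions \eqref{eqn:glue} define a subgroup of index $72$ in $A\oplus\Lambda$, which is therefore unimodular. The signature is clear.
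\end{proof}

From now on we identify $T$ with this lattice. Projection to $\Lambda$ gives an exact sequence
\[
0\longrightarrow T_0\longrightarrow T\longrightarrow\Lambda\longrightarrow0,\qquad T_0=2\Z\times6\Z\times6\Z\subset A.
\]
Call $v\in\Lambda$ \emph{admissible} if $6|v|^2\in\{9,10,11\}$.

\begin{lem}
\label{lem:roots}
\begin{itemize}
\item[i)] The roots of $T$ orthogonal to $T_0$ are the pairs $(0;v)$ with $v$ in
\[
R=\{\pm2k_i\}\cup\{\pm e_i\pm e_j\mid i\neq j\}.
\]
\item[ii)] If $v$ is admissible, then $T$ contains a root $(\xi;v)$ with $\xi^2<0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $(0;v)$ be a root. Then $a$ and $b$ are divisible by $3$, and $m_i\equiv a+b$ modulo $2$. If $a+b$ is odd, then $|v|^2\geq\frac32+\frac96>2$. If $a+b$ is even and $(a,b)\neq(0,0)$, then $|v|^2\geq\frac{18}6>2$. Hence $a=b=0$, the $m_i$ are even, and $d$ has integer coordinates with even sum. This gives (i).

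For (ii), put $r=12-6|v|^2\in\{1,2,3\}$. The $\xi$ satisfying \eqref{eqn:glue} form a coset of $T_0$, on which $3\xi_1^2-\xi_2^2-\xi_3^2\equiv r$ modulo $12$ by evenness. We need an element of the coset for which equality holds. Reducing modulo $3$ and $4$, we see that exactly $3-r$ of $\xi_2,\xi_3$ are prime to $3$, and exactly $4-r$ of $\xi_1,\xi_2,\xi_3$ are odd. Up to changing signs and exchanging $\xi_2$ with $\xi_3$, the coset therefore contains one of the following vectors:
\[
r=1:\ (1,1,1);\qquad r=2:\ (1,1,0),\ (3,4,3),\ (2,1,3);\qquad r=3:\ (1,0,0),\ (2,3,0).
\]
Each of them has $3\xi_1^2-\xi_2^2-\xi_3^2=r$.
\end{proof}

\subsubsection*{A line from a hexagon}
Let $\Omega_0=\Omega\cap(T_0\otimes\C)$. Taking orthogonal complements identifies $\Omega_0/\C^*$ with the hyperbolic plane of negative lines in $T_0\otimes\R$. Let $\Gamma_0\subset\Gamma$ be generated by the reflections in the following roots $\rho_1,\dots,\rho_6$ of $T_0$:
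\[
(2,0,0),\quad(4,6,0),\quad(8,12,6),\quad(10,12,12),\quad(8,6,12),\quad(4,0,6).
\]
The group $\Gamma_0$ acts trivially on $T_0^\perp$ and on $T/T_0$.

\begin{lem}
\label{lem:hexagon}
There is a $\C^*$-equivariant isomorphism $\Omega_0/\Gamma_0\cong\C^2\setminus0$.
\end{lem}

\begin{proof}
Each $\rho_i$ has product $-1$ with the negative vector $(1,1,1)$, and $\rho_i\cdot\rho_{i+1}=-4$ for all $i$ modulo $6$. Thus the $\rho_i$ are the vertices of a regular hexagon in the hyperbolic plane. The sides through $\rho_1$ are $\xi_2=0$ and $\xi_3=0$, so the hexagon is right-angled.

The reflection $s_{\rho_i}$ acts as the half-turn about the $i$-th vertex. These half-turns generate the orientation preserving subgroup of the group generated by reflections in the sides. The quotient by this subgroup is the double of the hexagon, a sphere with six cone points of order $2$. Its defining relations say that the six generators are involutions with product $1$. The product $s_{\rho_1}\cdots s_{\rho_6}$ acts on $T_0$ as $\pm1$ and has determinant $1$, so it is the identity. Therefore $\Gamma_0$ acts faithfully on the hyperbolic plane, and its non-trivial point stabilizers are the conjugates of the groups $\langle s_{\rho_i}\rangle$.

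These stabilizers fix the corresponding vectors $\omega\in\Omega_0$. So the tautological line bundle $\mathcal L$, with fibers $\C\omega$, descends to the quotient $\PP^1$, and $\Omega_0/\Gamma_0$ is the complement of its zero section. The tangent bundle of $\Omega_0/\C^*$ is $\Hom(\mathcal L,\mathcal L^\perp/\mathcal L)$, and the quadratic form trivializes the square of $\mathcal L^\perp/\mathcal L$. Hence $\deg\mathcal L$ is the degree of the orbifold canonical bundle, which is $-2+6\cdot\frac12=1$. Since $\lambda$ acts on $\Omega_0$ by $\lambda^{-1}$, the space $\Omega_0/\Gamma_0$ is equivariantly the complement of the zero section in $\mathcal L^{-1}=\O(-1)$. This is $\C^2\setminus0$.
\end{proof}

Let $\alpha:\Lambda\to\Z/n$ be a homomorphism, which we also view as a homomorphism on $T$. Then $\Gamma_0\subset\Gamma_\alpha$, so Lemma \ref{lem:hexagon} provides a line
\[
\sigma_0:\C^2\setminus0\cong\Omega_0/\Gamma_0\longrightarrow S_\alpha.
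\]

\begin{prop}
\label{prop:free}
Suppose the kernel of $\alpha:\Lambda\to\Z/n$ contains nine linearly independent admissible vectors and no element of $R$. Then $\sigma_0$ is free.
\end{prop}

\begin{proof}
A vector bundle on $\PP^1$ is globally generated if it has no non-zero map to $\O(-1)$. Let $\theta:N_{\sigma_0}\to\O(-1)$ be a map. For $\omega\in\Omega_0$, composing $\theta$ with $d\pi_\omega$ gives a linear form $\theta_\omega$ on the tangent space
\[
T_\omega\Omega=T_\omega\Omega_0\oplus(\Lambda\otimes\C),\qquad T_\omega\Omega_0=\omega^\perp\cap(T_0\otimes\C).
\]
We show that $\theta_\omega$ vanishes on both summands.

The tangent bundle of $\C^2\setminus0$ descends to $\O(1)^{\oplus2}$, which has no non-zero map to $\O(-1)$. Thus $\theta\circ d\sigma_0=0$. Since $\pi|_{\Omega_0}$ factors through $\sigma_0$, the form $\theta_\omega$ vanishes on $T_\omega\Omega_0$.

For fixed $v\in\Lambda\otimes\C$, the function $\omega\mapsto\theta_\omega(v)$ is holomorphic on $\Omega_0$. It is $\Gamma_0$-invariant because $\Gamma_0$ fixes $v$. An element $\lambda\in\C^*$ multiplies tangent vectors to $\Omega$ by $\lambda^{-1}$, and local sections of $\O(-1)$ are functions of degree $-1$ on $\C^2\setminus0$. Equivariance of $\theta$ therefore reads $\theta_{\lambda^{-1}\omega}(\lambda^{-1}v)=\lambda^{-1}\theta_\omega(v)$, so our function is also $\C^*$-invariant. It descends to $\PP^1$ and is constant.

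Now let $v$ be an admissible vector with $\alpha(v)=0$. Take a root $\delta=(\xi;v)$ as in Lemma \ref{lem:roots}(ii). Since $\xi^2<0$, some $\omega\in\Omega_0$ is orthogonal to $\xi$, and hence to $\delta$. The reflection $s_\delta$ lies in $\Gamma_\alpha$, fixes $\omega$, and negates the tangent vector $\delta$. Therefore $d\pi_\omega(\delta)=0$. Since $\xi\in T_\omega\Omega_0$, we obtain
\[
\theta_\omega(v)=\theta_\omega(\delta)-\theta_\omega(\xi)=0.
\]
By constancy, this holds for all $\omega\in\Omega_0$. Such vectors $v$ span $\Lambda\otimes\C$, so every $\theta_\omega$ is zero.

For general $\omega\in\Omega_0$ we have $R_\omega=R$ by Lemma \ref{lem:roots}(i). As $\alpha$ kills no element of $R$, Lemma \ref{lem:stabilizers}(iii) shows that $d\pi_\omega$ is an isomorphism. Hence $\theta=0$.
\end{proof}

\subsubsection*{Two linear forms}
Define linear forms $\varphi$ and $\psi$ by the following values.
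\[
\begin{array}{c|rrrr|rrr|rr}
 &e_1&e_2&e_3&e_4&k_1&k_2&k_3&f&g\\ \hline
2\varphi&17&25&1&37&33&29&9&4&9\\
2\psi&-11&-21&9&5&10&-26&40&-5&-1
\end{array}
\]
The lattice $\Lambda$ is generated by the vectors $e_i\pm e_j$, $h_{++++}+f$, $e_1+g$ and $h_{++++}+e_1+k_i$. Both forms take integer values on these generators. Their absolute values on $R$ are
\begin{equation}
\label{eqn:rootvalues}
\begin{aligned}
|\varphi|&:\quad 4,\,6,\,8,\,9,\,10,\,12,\,13,\,18,\,19,\,21,\,27,\,29,\,31,\,33,\\
|\psi|&:\quad 1,\,2,\,3,\,5,\,6,\,7,\,8,\,10,\,13,\,15,\,16,\,26,\,40.
\end{aligned}
\end{equation}
In particular, both forms map $\Lambda$ onto $\Z$. We can now prove the existence statement of Theorem \ref{thmintro:main}.

\begin{thm}
\label{thm:main}
For every positive integer $n\leq42$, there is a nodal hypersurface $X$ such that the Brauer group of the rationally connected threefold $\Xt$ contains an element of order $n$.
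\end{thm}

\begin{proof}
Every positive integer $n\leq21$ divides an integer between $22$ and $42$, so we may assume $22\leq n\leq42$. Let $\alpha:\Lambda\to\Z/n$ be the reduction of $\psi$ if $n\in\{27,29,31,33\}$, and the reduction of $\varphi$ otherwise. Then $\alpha$ is surjective, and by \eqref{eqn:rootvalues} it kills no element of $R$. By Propositions \ref{prop:brauer} and \ref{prop:free}, it is enough to find nine independent admissible vectors in its kernel.

The following seven vectors are admissible, and are killed by both $\varphi$ and $\psi$:
\begin{gather*}
-e_1+2f+g,\qquad e_2-k_2+f,\qquad e_3+2f-g,\qquad -e_4+k_1+f,\\
h_{-++-}-f+2g,\qquad h_{-+-+}-f-2g,\qquad k_1-k_2-k_3-f+g.
\end{gather*}
Modulo $f$ and $g$, their span contains $e_1$, $e_3$, $e_2-e_1$ and $e_3-e_4$, and then $k_1$, $k_2$ and $k_3$. So they are independent.

The admissible vector $k_1-k_2+k_3-f-g$ has $(\varphi,\psi)=(0,41)$, and the admissible vector $h_{++++}+k_1+g$ has $(\varphi,\psi)=(41,0)$. Thus each of $\varphi$ and $\psi$ kills eight independent admissible vectors.

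For the ninth, any admissible vector on which the chosen form takes the value $n$ will do. It lies in the kernel of $\alpha$, and it is independent of the other eight because $n\neq0$ in $\Z$. The table lists one for each $n$; a star marks the cases that use $\psi$.
\[
\begin{array}{l|l||l|l}
n&\text{vector}&n&\text{vector}\\ \hline
22&k_1+k_2-2g&33^*&-e_2+k_3-f\\
23&k_2+k_3+2f&34&h_{++-+}+k_2\\
24&k_1+k_2-k_3+f-g&35&k_1+k_2+2f\\
25&k_1+k_3+2f&36&h_{++-+}+k_1\\
26&h_{+--+}+k_2+g&37&e_4+k_1+f\\
27^*&e_3+k_3-f&38&k_1+k_2+k_3-f+g\\
28&k_2+k_3+2g&39&h_{++++}+k_2+g\\
29^*&h_{--+-}+k_3&40&k_1+k_2+2g\\
30&k_1+k_3+2g&41&h_{++++}+k_1+g\\
31^*&-k_1-k_2+k_3-f-g&42&k_1+k_2+k_3+f+g\\
32&h_{++++}+k_1-g&&
\end{array}
\]
This completes the proof.
\end{proof}

\begin{thm}
\label{thm:torsion}
If $X\subset\PP(1,1,6,14,21)$ is a very general hypersurface of degree $42$, then $\Tor(\Xt)$ is $L$ or $2L$.
\end{thm}

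\begin{proof}
The varieties $X'_\tau\subset\bP'$ form a flat projective family with generically reduced fibers over the affine space of all lines $\tau$ in $\C^{11}$. For general $\tau$, the variety $X'_\tau$ is smooth and equals $\Xt_\tau$. In such a family, the torsion order of any given fiber, smooth or not, divides the torsion order of a very general fiber \cite[Corollary 1.6]{CL}.

For each $n\leq42$, let $X_n$ be the hypersurface given by Theorem \ref{thm:main}. Then $n$ divides $\Tor(\Xt_n)$, which equals $\Tor(X'_n)$ because \eqref{eqn:ch0} is an isomorphism. Hence $L$ divides $\Tor(\Xt)$ for very general $X$. Theorem \ref{thm:vanishing} gives the upper bound.
\end{proof}

\subsubsection*{Brauer groups of rationally connected threefolds}
For the larger primes, the examples cannot be reproduced by fibrations, even stably.

\begin{cor}
\label{cor:fibrations}
Suppose $n\leq42$ has a prime factor $\ell\geq7$, and let $X$ be as in Theorem \ref{thm:main}. No threefold stably birational to $X$ is a conic bundle over a surface or a del Pezzo fibration over a curve.
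\end{cor}

\begin{proof}
Such a threefold would be rationally connected, so the base of the fibration would be rational. The Brauer group of a smooth projective model could then involve only the primes $2$, $3$ and $5$ \cite[Remark 4.10]{Asok}. But this group is isomorphic to $\Br(\Xt)$.
\end{proof}

By the minimal model program, a prime larger than $41$ could only come from a terminal Fano threefold. Corollary \ref{cor:vanishing} rules out the nodal hypersurfaces of degree $42$. Its proof uses the degree, however, and there are terminal Fano hypersurfaces of larger degree.

\begin{question}
Is there a smooth projective rationally connected complex threefold with a Brauer class of prime order $\ell\geq43$? In particular, does one arise from a hypersurface of degree $66$ in $\PP(1,5,6,22,33)$ with nodes?
\end{question}

Theorems \ref{thm:vanishing} and \ref{thm:main} decide, for every prime power other than $64$, whether it is the order of a Brauer class on the resolution of a nodal hypersurface of degree $42$. The remaining case would be settled by a positive answer to the following question.

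\begin{question}
Is the torsion order in Theorem \ref{thm:torsion} equal to $L$?
\end{question}

\end{document}
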